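\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{Definition}{Definition}


\begin{document}

\title[Vacuum spacetimes without CMC slices]
{Vacuum spacetimes without constant mean curvature slices on every
closed manifold of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed manifold of dimension $n\geq4$, the sphere included,
carries a nonempty open set of vacuum initial data whose maximal developments
have no Cauchy hypersurface of constant mean curvature. We also obtain
asymptotically Euclidean vacuum data on $\R^n$ whose developments have no
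maximal Cauchy hypersurface. Both results come from a local obstruction, which
can be inserted in any region without KIDs and which leaves the topology
unchanged.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A maximal globally hyperbolic solution $(Z,\gamma)$ of the Einstein equations
$\Ric_\gamma=0$ is determined \cite{CBG} by a vacuum initial data set
$(M,g,K)$. This consists of an $n$-dimensional manifold, a Riemannian metric
and a symmetric $2$-tensor such that
\begin{eqnarray}
\dv_g K-d(\tr_g K)&=&0\,,\label{mom}\\
R_g-|K|_g^2+(\tr_g K)^2&=&0\,.\label{ham}
\end{eqnarray}
We call $(Z,\gamma)$ the \emph{development} of the data. All data are smooth,
$M$ is connected, and a \emph{slice} is a smooth spacelike Cauchy hypersurface.
For a spacelike hypersurface with future unit normal $N$ we set
$K(e,e')=\gamma(\nabla_eN,e')$ and $H=\tr K$, so that $H>0$ means expansion.
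The hypersurface is CMC if $H$ is constant and maximal if $H=0$.

The conformal method and many results on the evolution problem start from a CMC
slice, and one would like to know which vacuum spacetimes have one, see
\cite{DH}. By \eqref{ham}, a maximal slice has nonnegative scalar curvature.
This excludes maximal slices on many manifolds, as was exploited by Brill
\cite{Brill}, Witt \cite{Witt} and Isenberg, Mazzeo and Pollack \cite{IMP}.
Bartnik \cite{B88} joined an expanding and a contracting torus to obtain a dust
spacetime with no CMC slice at all. Vacuum examples on $T^3\#T^3$ are due to
Chru\'sciel, Isenberg and Pollack \cite{CIP}, and Ling and Ohanyan \cite{LO}
extended them to doubles of other non-spherical irreducible $3$-manifolds. A
related obstruction to the coexistence of expanding and contracting slices on
enlargeable manifolds was found by Gl\"ockle \cite{Gl}.

All these results concern manifolds which have no metric of positive scalar
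curvature (after compactification, in the asymptotically Euclidean case). They
leave open whether a vacuum spacetime with slices $S^n$ must have a CMC slice,
and whether an asymptotically Euclidean one with slices $\R^n$ must have a
maximal slice. Moreover, the arguments of \cite{CIP,LO} need an exact
time-reversing symmetry. Dilts and Holst \cite{DH} conjecture that the absence
of CMC slices nevertheless occurs on an open set of data.

In this paper we settle these questions for $n\geq4$, with openness understood
in the $C^\infty$ topology. Our method does not apply to $n=3$.

\subsection{Contracting cores}

We first rule out slices with $H\geq0$, by means of a compact piece of the data
which has this effect whatever the rest of the data may be.

\begin{Definition}[Cores]
Let $(Q,g,K)$ be vacuum data on a compact $n$-manifold with boundary. We call
them a \emph{contracting core} if $(g,K)$ has a $C^\infty$ neighborhood
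$\mathcal U$ with the following property. If $(M',g',K')$ is any
$n$-dimensional vacuum initial data set and $\iota:Q\to M'$ is an embedding with
$\iota^*(g',K')\in\mathcal U$, then every slice of the development of
$(M',g',K')$ has a point where $H<0$.
\end{Definition}

The construction of a core has four steps. First, using a knotted $2$-sphere in
$S^4$, we find a compact domain $X\subset\R^n$ which has no metric with
nonnegative scalar curvature and strictly mean convex boundary. Every
$n$-manifold contains a copy of $X$. Second, by pinching a thin neck along
$\partial X$, we produce contracting vacuum data in which the boundary $Y$ of
such a copy is untrapped. Then $Y$ is strictly mean convex in every spacelike
graph over this domain which spans it, so none of these graphs is maximal.
Third, we show that a slice with $H\geq0$ passing in the past of $Y$ would allow
us to solve the Dirichlet problem for a maximal graph. Finally, we build a
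barrier which forces every slice with $H\geq0$ to pass in the past of $Y$. The
barrier avoids the domain of influence of two small balls, in which the data can
therefore be changed freely. No information on the long time behavior of the
development is needed. The outcome is the following.

\begin{teor}[Contracting cores]\label{T1}
Let $M$ be a closed manifold of dimension $n\geq4$. There are a metric $g$ on
$M$ with $R_g=-n(n-1)$ and two smooth open balls $V_1,V_2\subset M$ with
disjoint closures such that
\begin{enumerate}
\item the vacuum data $(g,\pm g)$ have no nontrivial KIDs on $V_1$ or on $V_2$;
\item $(M\setminus(V_1\cup V_2),\,g,\,-g)$ is a contracting core.
\end{enumerate}
\end{teor}

Here a KID on an open set is a pair $(\psi,\xi)$, a function and a vector field,
annihilated by the adjoint of the linearized constraint operator. No boundary
condition is imposed.

Reversing time, we see that all vacuum data near $(M,g,g)$ are expanding and
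that their developments contain no maximal slice. The closed universe recollapse
conjecture \cite{BGT} predicts a maximal slice for the topologies $S^3$ and
$S^1\times S^2$; see \cite{GR} for the question of recollapse in higher
dimensions. By Theorem \ref{T1}, the analogous prediction for $S^n$ and
$S^1\times S^{n-1}$, $n\geq4$, fails on an open set of vacuum data.

\subsection{Localized obstruction}

Taking $M=S^n$ in Theorem \ref{T1}, we obtain a core which can be attached to
another initial data set without changing the manifold. Following the idea of
\cite{B88}, we attach it together with its time reverse.

\begin{teor}[Localized obstruction]\label{T2}
Let $(M,g,K)$ be a vacuum initial data set of dimension $n\geq4$. Let
$\Omega\subset M$ be a nonempty relatively compact open set with smooth boundary
and without nontrivial KIDs. Then there are vacuum data $(\hat g,\hat K)$ on the
same manifold $M$ such that
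\begin{enumerate}
\item $(\hat g,\hat K)=(g,K)$ on $M\setminus\Omega$;
\item for all vacuum data on $M$ which are sufficiently close to
$(\hat g,\hat K)$ in $C^\infty(\overline\Omega)$, the mean curvature of every
slice of the development takes both positive and negative values.
\end{enumerate}
\end{teor}

There is no assumption of compactness, completeness or asymptotic behavior. In
particular we have

\begin{cor}\label{C}
Let $n\geq4$.
\begin{enumerate}
\item On every closed $n$-manifold there is a nonempty $C^\infty$-open set of
vacuum initial data whose developments have no CMC slice.
\item On $\R^n$ there are complete asymptotically Euclidean vacuum data, with
$K$ compactly supported, whose development has no CMC slice and thus no maximal
slice. The same holds for all nearby vacuum data.
\end{enumerate}
\end{cor}

From now on $n\geq4$.

\section{The geometric construction}\label{geom}

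In this section we construct the domain $X$, a local model without symmetries,
and a family of metrics $g_\ep$ with a thin neck. The mean curvature of a
boundary is the tangential divergence of its outward unit normal, so it is
positive for a Euclidean ball.

\subsection{A knotted domain}

\begin{prop}\label{knot}
There is a compact connected domain $X\subset\R^n$, with smooth boundary
diffeomorphic to $S^2\times T^{n-3}$, which has no Riemannian metric with
$R\geq0$ and $H_{\partial X}>0$.
\end{prop}

\begin{proof}
Let $F$ be the $4$-fold cyclic cover of $S^3$ branched along the figure eight
knot. It is a closed orientable hyperbolic manifold \cite{HKM,HLM}. Let $F_0$ be
$F$ minus an open ball. Zeeman's theorem \cite{Z} states that the $k$-twist spin
of a knot is a smooth $2$-sphere in $S^4$ whose exterior fibers over $S^1$, with
the punctured $k$-fold cyclic branched cover as fiber and with structure group
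$\mathbb Z_k$. For the figure eight knot and $k=4$, this exterior is a compact
domain $X_4\subset\R^4$ with boundary $S^2\times S^1$, and it is finitely covered
by $F_0\times S^1$. Since $\R\times T^{j}$ embeds in $\R^{j+1}$, the product
$X:=X_4\times T^{n-4}$ embeds in $\R^n$. It is finitely covered by
$F_0\times T^{n-3}$.

Suppose that $X$ has a metric with $R\geq0$ and $H_{\partial X}>0$. Solve
$\Delta u=-1$ with $u=0$ on $\partial X$ and multiply the metric by
$(1+su)^{4/(n-2)}$. For small $s>0$ this gives $R>0$ and $H_{\partial X}>0$.
Lift this metric to $F_0\times T^{n-3}$. By \cite[Theorem 5.7]{GL80}, the double
of a compact manifold with positive scalar curvature and positive boundary mean
curvature has a metric of positive scalar curvature. Here the double is
$(F\#\overline F)\times T^{n-3}$. It is spin and has a map of degree one to the
nonpositively curved manifold $F\times T^{n-3}$. Such a manifold is enlargeable
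and has no metric of positive scalar curvature \cite{GL83}, a contradiction.
\end{proof}

\subsection{A metric without local conformal symmetries}

The absence of local conformal Killing fields is generic \cite{BCS}. We give an
explicit example, whose particular form will be useful in Section \ref{appl}.

Recall that round spheres in $\R^n$ correspond, up to sign, to unit spacelike
vectors of $\R^{n+1,1}$. In suitable linear coordinates, the vector of the sphere
with center $c$ and radius $s$ is proportional to $(1,c,|c|^2-s^2)$. We can thus
choose $n+2$ disjoint closed round balls in $\{1/2<|x|<1\}$ whose boundary
spheres give a basis of $\R^{n+1,1}$. Let $\mathcal D$ be the union of their
images under the dilations by $2^{-j}$, $j\geq0$. In the interior of each ball of
$\mathcal D$, with center $c$ and radius $s$, let $\eta$ be a positive multiple of
$\exp(-1/(s^2-|x-c|^2))$, and let $\eta=0$ elsewhere. If the multiples are small
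and decrease fast enough, then $\eta$ is smooth and as small as we wish in $C^2$.
We set
$$
g_*\,:=\,(1+\eta)^2dx_1^2+dx_2^2+\dots+dx_n^2\,,\qquad
\mathbb B_j\,:=\,\{|x|<2^{-j}\}\,.
$$

\begin{lem}\label{ckv}
The support of the Weyl tensor of $g_*$ is $\mathcal D\cup\{0\}$. For every
$j\geq0$, the metric $g_*$ has no nontrivial conformal Killing field on
$\mathbb B_j$.
\end{lem}

\begin{proof}
In the obvious orthonormal frame, the only curvature components are, up to
symmetries, $R_{1a1b}=-\partial_a\partial_b\eta/(1+\eta)$ with $a,b\geq2$. Hence
$W_{1213}=\frac{n-3}{n-2}R_{1213}$. In the interior of each ball of $\mathcal D$,
the function $\partial_2\partial_3\eta$ is analytic and not identically zero. This
proves the first claim.

Let $\xi$ be a conformal Killing field on $\mathbb B_j$. Its local flow preserves
the support of $W$, so $\xi$ is tangent to the boundary spheres of $\mathcal D$.
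The set $\mathbb B_j\setminus(\mathcal D\cup\{0\})$ is connected and $g_*$ is
Euclidean there. By Liouville's theorem, $\xi$ is given on this set by an element
of $\mathfrak{so}(n+1,1)$. By the tangency, this element annihilates the unit
vectors of all the boundary spheres in $\mathbb B_j$. These span $\R^{n+1,1}$, so
$\xi$ vanishes on an open set. Being determined by its $2$-jet at a point, it
vanishes on $\mathbb B_j$.
\end{proof}

\subsection{The neck}

We now write $M$ as a connected sum along a submanifold of codimension three. As
in the generalized connected sums of Mazzieri \cite{Mazz} and of Delay and
Mazzieri \cite{DM}, the neck is modeled on the product of this submanifold with a
Schwarzschild space.

Let $M$ be closed and place $X$ in a coordinate ball of $M$. Let $L=T^{n-3}$, with
a flat metric $g_L$, and let $\mathbb D\subset\R^3$ be the closed unit ball, with
the Euclidean metric $\delta$. Filling in both sides of $\partial X$, we obtain two
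closed connected manifolds
$$
M_1:=X\cup(\mathbb D\times L)\,,\qquad
M_2:=(M\setminus\operatorname{int}X)\cup(\mathbb D\times L)\,.
$$
Choose metrics $g_1,g_2$ on them which equal $\delta+g_L$ on $\mathbb D\times L$. We
prescribe $g_2$ on three further regions, disjoint from each other and from
$\mathbb D\times L$. Two of them are neighborhoods of points $p_1,p_2$, isometric to
a neighborhood of $0$ in $(\R^n,g_*)$. The third is a copy $U$ of
$[0,\pi]\times T^{n-1}$, on which
$$
g_2\,=\,ds^2+e^{4s}dy_1^2+e^{-4s}dy_2^2+dy_3^2+\dots+dy_{n-1}^2\,.
$$
On $U$ we have $R_{g_2}=-8$ and $\Delta_{g_2}\sin s=-\sin s$.

Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ near $1$.
For $0<\ep<1/4$, remove $\{|x|<\ep\}\times L$ from $M_1$ and $M_2$, and on
$\{\ep\leq|x|\leq1\}\times L$ replace the metric by
$$
\theta_\ep^4\,\delta+g_L\,,\qquad \theta_\ep:=1+\ep\,\chi(|x|)/|x|\,.
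$$
The inversion in $\{|x|=\ep\}$ is an isometry of $(1+\ep/|x|)^4\delta$. Hence,
identifying the two boundaries, we recover the manifold $M$ with a smooth metric
$g_\ep$. On the modified region its scalar curvature is
$-8\theta_\ep^{-5}\Delta_\delta\theta_\ep$, which vanishes for $|x|\leq1/2$ and is
$O(\ep)$ elsewhere. Thus $R_{g_\ep}\geq-C_0$, with $C_0$ independent of $\ep$.
Moreover $g_\ep\to g_2$ smoothly on compact subsets of
$M_2\setminus(\{0\}\times L)$.

\section{The Hamiltonian constraint}

For $K=\pm g$, equation \eqref{mom} holds automatically and \eqref{ham} becomes
$R_g=-n(n-1)$. We solve this equation in the conformal class of $g_\ep$.

\begin{prop}\label{data}
Every closed $n$-manifold $M$ has a metric $g$, a compact domain $P$ and two
points $p_1,p_2\notin P$ such that
\begin{enumerate}
\item $R_g=-n(n-1)$;
\item $P$ is diffeomorphic to $X$, and $Y:=\partial P$ has mean curvature
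$H_Y>n-1$;
\item each $p_i$ lies in arbitrarily small smooth balls on which $(g,\pm g)$ has
no nontrivial KIDs.
\end{enumerate}
\end{prop}

\begin{proof}
Put $c_n=\frac{4(n-1)}{n-2}\leq6$ and $q=\frac{n+2}{n-2}$. The metric
$g=\varphi^{4/(n-2)}g_\ep$ satisfies (1) if
\begin{equation}\label{lich}
-c_n\Delta_{g_\ep}\varphi+R_{g_\ep}\varphi+n(n-1)\varphi^q\,=\,0\,.
\end{equation}
Choose $0<c<C$ with $n(n-1)c^{q-1}\leq2$ and $n(n-1)C^{q-1}\geq C_0$. The constant
$C$ is a supersolution. The function $\underline\varphi$, equal to $c\sin s$ on $U$
and to $0$ elsewhere, is a weak subsolution, because $c_n-8\leq-2$. So \eqref{lich}
has a solution with $\underline\varphi\leq\varphi_\ep\leq C$. It is positive by the
strong maximum principle, and therefore smooth.

The bounds do not depend on $\ep$. Along a sequence $\ep\to0$, the functions
$\varphi_\ep$ therefore converge in $C^2_{\rm loc}(M_2\setminus(\{0\}\times L))$ to a
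bounded solution $\varphi\geq\underline\varphi$ of the same equation for $g_2$. As
$\{0\}\times L$ has codimension three, $\varphi$ solves the equation on all of $M_2$
in the sense of distributions. Hence it is smooth and positive on $M_2$. For the
metric $\varphi^{4/(n-2)}g_2$, the mean curvature of $\{|x|=s_0\}\times L$ in the
direction of increasing $|x|$ is
$$
\varphi^{-2/(n-2)}\big(2/s_0+O(1)\big)\,,\qquad s_0\to0\,.
$$
Fix $s_0$ so that this exceeds $n$. Then fix $\ep<s_0$ in the sequence, so small that
the mean curvature for $g=\varphi_\ep^{4/(n-2)}g_\ep$ exceeds $n-1$. Let $P$ be the
part of $M$ coming from $M_1$, together with the collar
$\{\ep\leq|x|\leq s_0\}\times L$ coming from $M_2$. This gives (2).

A KID $(\psi,\xi)$ satisfies $\mathcal L_\xi g=\pm2\psi K$, the sign depending on
conventions. If $K=\pm g$, then $\xi$ is conformal Killing. On the balls
$\mathbb B_j$ around $p_i$, with $j$ large, $g$ is conformal to $g_*$. Lemma
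\ref{ckv} gives $\xi=0$, and then $\psi=0$. This proves (3).
\end{proof}

For the data $(g,-g)$ we have $\tr_YK=-(n-1)$. So (2) says that $Y$ is
\emph{untrapped}, that is,
\begin{equation}\label{untr}
H_Y\,>\,|\tr_YK|\,.
\end{equation}

\section{The maximal hypersurface equation: existence of solutions}

In this section $(Z,\gamma)$ is globally hyperbolic and Ricci flat. For two sets
$A,A'$, let $d(A,A')$ be the supremum of the lengths of future causal curves from
$A$ to $A'$, and $0$ if there is none. Suppose that $A$ is compact and that $A'$ is
compact or a slice. Then $J^+(A)\cap A'$ is compact. So $d(A,A')$ is finite and, if
positive, it is attained by a timelike geodesic. We will use the following classical
comparison several times.

\begin{lem}\label{comp}
Let a future timelike geodesic $\sigma$ maximize length from a spacelike
hypersurface $A$ to a spacelike hypersurface $A'$, and let its endpoints $a,a'$ be
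interior points. Then $H_{A'}(a')\leq H_A(a)$.
\end{lem}

\begin{proof}
The geodesic is orthogonal to both hypersurfaces. Add up the second variations of
length along $n$ parallel orthonormal fields normal to $\sigma$, with endpoints
moving in $A$ and $A'$. This gives
$H_{A'}(a')-H_A(a)+\int\Ric(\dot\sigma,\dot\sigma)\leq0$.
\end{proof}

The next result is an instance of the barrier method of Gerhardt \cite{Ge} and
Bartnik \cite{B84}. The gradient estimate is that of \cite{B84}. We include the
argument in the form needed here.

\begin{prop}\label{dir}
Let $S$ be a slice, and let $P\subset S$ be a compact connected domain with nonempty
smooth boundary $Y$, such that $H_S=-n$ on $P$. Suppose that $Y\subset I^+(\Sigma)$
for some slice $\Sigma$ with $H_\Sigma\geq0$. Then $Y$ bounds a maximal hypersurface
diffeomorphic to $P$, smooth and spacelike up to the boundary. If moreover
\eqref{untr} holds in $S$, then $P$ has a metric with $R\geq0$ and
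$H_{\partial P}>0$.
\end{prop}

\begin{proof}
By \cite{BS} we can write $Z=\R\times S$ and $\gamma=-\alpha^2dt^2+g_t$, with
$S=\{t=0\}$. The slice $\Sigma$ is the graph of a function $f$ on $S$. For
$h\in(0,n]$ we look for a smooth function $u$ on $P$, with spacelike graph $P_h$,
such that
\begin{equation}\label{cmc}
H_{P_h}=-h\,,\qquad u|_Y=0\,.
\end{equation}
For $h=n$ we take $u=0$. We now estimate an arbitrary solution with $0<h<n$.

\smallskip
\textbf{Step 1.} We claim that $f\leq u\leq0$.

Extend $u$ by zero to $S$. A future timelike curve which meets the extended graph
passes there from $\{t<u\}$ to $\{t>u\}$, and this is also true at points of $Y$. So it
meets the graph at most once, and $P_h$ is achronal.

If $u>0$ somewhere, then $d(P,P_h)>0$. A maximizing geodesic has no endpoint on $Y$,
since $Y$ lies in both achronal sets $P$ and $P_h$. Lemma \ref{comp} gives
$-h\leq-n$, which is false. If $u<f$ somewhere, then $d(P_h,\Sigma)>0$. A maximizing
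geodesic does not start on $Y$, since $Y\subset I^+(\Sigma)$. Lemma \ref{comp} gives
$0\leq-h$, which is false as well.

\smallskip
\textbf{Step 2.} Let $T=\alpha^{-1}\partial_t$. Denote by $N$, $K$, $D$, $\Delta$ the
future normal, second fundamental form, gradient and Laplacian of $P_h$, and regard
$u$ as $t|_{P_h}$. We claim that $\omega:=-\gamma(T,N)\geq1$ is bounded independently
of $h$.

By Step 1, $P_h$ lies in a fixed compact set. The constants below depend only on the
geometry near this set and on $Y$. In a fixed Riemannian metric on $Z$, the vector $N$
and the unit tangent vectors $e$ of $P_h$ have size $O(\omega)$. The tangential part of
$T$ is $-\alpha Du$, so $\alpha^2|Du|^2=\omega^2-1$. Since $H$ is constant and
$\Ric_\gamma=0$, the Codazzi equation gives $\Delta N=|K|^2N$. Differentiating $\omega$
and $u$, we get
\begin{equation}\label{om}
\begin{gathered}
e(\omega)=\alpha K(e,Du)+O(\omega^2)\,,\qquad \Delta u=O(\omega^2)\,,\\
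\Delta\omega=|K|^2\omega+O(\omega^3+\omega^2|K|)\,.
\end{gathered}
\end{equation}
Let $\lambda\geq1$ be a large constant and let $x$ be a maximum point of
$w=\log\omega-\lambda u$. Suppose that $\omega(x)\geq2$. Then $|Du|$ is comparable to
$\omega$ at $x$, and we put $e=Du/|Du|$. If $x$ is an interior point, then $e(w)=0$. If
$x\in Y$, then $e$ is the outward conormal, because $u\leq0$ and $u|_Y=0$, so
$e(w)\geq0$. In both cases \eqref{om} and $\alpha|Du|\leq\omega$ yield, for large
$\lambda$,
\begin{equation}\label{Kee}
K(e,e)\,\geq\,\lambda|Du|-C\omega\,>\,0\qquad\hbox{at }x\,.
\end{equation}

If $x\in Y$, then $K(e,e)=-h-\tr_YK$. Up to sign, $\tr_YK$ is the product of $N$ with the
mean curvature vector of the fixed submanifold $Y\subset Z$. So $K(e,e)=O(\omega)$, which
contradicts \eqref{Kee} for large $\lambda$.

If $x$ is an interior point, then $|D\log\omega|=\lambda|Du|$ at $x$, and
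$$
|K|^2\,\geq\,K(e,e)^2+\frac{(h+K(e,e))^2}{n-1}\,\geq\,\Big(1+\frac1n\Big)K(e,e)^2\,.
$$
We absorb $C\omega|K|$ into a small multiple of $|K|^2$, at the cost of a multiple of
$\omega^2$. Then \eqref{om} and \eqref{Kee} give
$$
0\,\geq\,\Delta w\,\geq\,|K|^2-C\omega|K|-\lambda^2|Du|^2-C\lambda\omega^2
\,\geq\,\frac{\lambda^2}{2n}|Du|^2-C'\lambda\omega^2\,.
$$
This is again impossible for large $\lambda$. Hence $\omega(x)\leq2$ for a value of
$\lambda$ independent of $h$, and $\omega\leq2\exp(\lambda\max_P|f|)$ everywhere.

\smallskip
\textbf{Step 3.} By Steps 1 and 2, \eqref{cmc} is a quasilinear Dirichlet problem which is
uniformly elliptic on its solutions, with uniform $C^1$ bounds. The global H\"older estimate
for the gradient \cite[Chapter 13]{GT} and the Schauder estimates bound all derivatives of
$u$, uniformly in $h$. The linearization at a solution is
$\dot u\mapsto(\Delta-|K|^2)(\alpha\omega\dot u)$, which is invertible under Dirichlet
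conditions. So the set of $h\in(0,n]$ for which \eqref{cmc} is solvable is nonempty, open and
closed. Letting $h\to0$ along a subsequence, we obtain a maximal graph $P_0$, smooth and
spacelike up to $Y$.

By \eqref{ham}, the scalar curvature of $P_0$ is $|K|^2\geq0$. Let $\nu$ be the outward conormal
of $P$ in $S$. Since $P_0$ is a graph over $P$, its outward conormal is
$\cosh\beta\,\nu+\sinh\beta\,T$ for some function $\beta$ on $Y$. The mean curvature of $Y$ in
$P_0$ is then $\cosh\beta\,H_Y+\sinh\beta\,\tr_YK_S$, which is positive by \eqref{untr}.
\end{proof}

\section{The barrier: a priori bound for the slices}

In this section we verify the hypothesis $Y\subset I^+(\Sigma)$ of Proposition \ref{dir} and
prove Theorem \ref{T1}. Since the data will be changed near $p_1$ and $p_2$, the barrier must
have a boundary, and we have to deal with maximizing geodesics which start there. We arrange
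that they begin to focus before they can enter the unknown part of the spacetime.

\subsection{Barriers with boundary}

Let $B\subset Z$ be a compact spacelike hypersurface with boundary $\Gamma$, future unit normal
$N$ and outward unit conormal $\nu$. Let $E$ be the exponential map on the rank two normal bundle
of $\Gamma$ in $Z$. Let $J$ be its Jacobian with respect to the product of the volume density of
$\Gamma$ and the Lorentzian area density of the fibers. Given $r>0$, set
$$
v_{b,c}\,:=\,\frac{\sqrt5\,r}{6+9c}\,\big(N(b)+c\,\nu(b)\big)\,,\qquad b\in\Gamma\,,\ c\in[0,1]\,.
$$
These are future causal vectors of Lorentzian length less than $r$.

\begin{Definition}[Barrier]
We say that $B$ is an \emph{$r$-barrier} for a set $Y\subset Z$ if
\begin{itemize}
\item[(B1)] $H_B<0$;
\item[(B2)] for every $v=v_{b,c}$, the point $E(sv)$ is defined and $J(sv)>0$ for $0\leq s\leq1$,
and $\frac{d}{ds}\big|_{s=1}\log J(sv)<-1$;
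\item[(B3)] every point of $Y$ is reached from $B$ by a future timelike curve of length greater
than $r$.
\end{itemize}
\end{Definition}

\begin{lem}\label{bar}
Let $Z$ be globally hyperbolic and Ricci flat, and let $B$ be an $r$-barrier for $Y$. Then
$Y\subset I^+(\Sigma)$ for every slice $\Sigma$ with $H_\Sigma\geq0$.
\end{lem}

\begin{proof}
Otherwise some point of $Y$ lies in $J^-(\Sigma)$, and $\ell:=d(B,\Sigma)>r$ by (B3). Let
$\sigma:[0,\ell]\to Z$ be a maximizing unit speed geodesic, starting at $b\in B$.

\smallskip
\textbf{Case 1.} If $b\notin\Gamma$, then Lemma \ref{comp} and (B1) give
$H_\Sigma(\sigma(\ell))<0$, a contradiction.

\smallskip
\textbf{Case 2.} Let $b\in\Gamma$. By the first variation formula, $\dot\sigma(0)$ is normal to
$\Gamma$ and $\gamma(\dot\sigma(0),\nu)\geq0$. Hence $\tau\dot\sigma(0)=v:=v_{b,c}$ for some
$c\in[0,1)$, where $\tau=|v|<r<\ell$. By (B2), $E$ is a local diffeomorphism at $v$. Let $A$ be
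the image under $E$ of the normal vectors of length $\tau$ close to $v$. By the Gauss lemma, $A$ is
a spacelike hypersurface orthogonal to the radial geodesics. In polar coordinates $(\tau,\beta)$
the area density of a fiber is $\tau\,d\tau\,d\beta$, so
$$
H_A(\sigma(\tau))\,=\,\partial_\tau\log(\tau J)
\,=\,\frac1\tau\Big(1+\frac{d}{ds}\Big|_{s=1}\log J(sv)\Big)\,<\,0\,.
$$
Every point of $A$ is reached from $B$ by a timelike curve of length $\tau$. Thus
$\sigma|_{[\tau,\ell]}$ maximizes length from $A$ to $\Sigma$. Lemma \ref{comp} gives
$H_\Sigma(\sigma(\ell))<0$, again a contradiction.
\end{proof}

\subsection{Construction of the barrier}

Let $M$, $g$, $P$, $Y$, $p_1$, $p_2$ be as in Proposition \ref{data}, and let $(Z_0,\gamma)$ be the
development of $(M,g,-g)$.

\begin{prop}\label{exbar}
For small $r>0$ there is an $r$-barrier $B$ for $Y$ in $Z_0$. Moreover $P$, $B$, the geodesic
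segments in {\rm(B2)} and the curves in {\rm(B3)} lie in a compact set $\mathcal C$ which is
disjoint from $J^\pm(p_1)$ and $J^\pm(p_2)$.
\end{prop}

\begin{proof}
Near $M$ we use Gaussian coordinates, $\gamma=-dt^2+g_t$, and we write
$K_t=\frac12\partial_tg_t$. The mean curvature of a spacelike graph $t=u(x)$ is given by
\begin{equation}\label{graph}
\omega^{-1}H\,=\,\tr K_t+\Delta u+\omega^2\,(D^2u-K_t)(Du,Du)\,,
\end{equation}
where $\omega=(1-|Du|^2)^{-1/2}$. Here the norms and derivatives are those of the metric $g_t$,
evaluated at $t=u(x)$.

Let $\rho$ be the $g$-distance to $\{p_1,p_2\}$. Fix $\rho_1>0$ so that $\{\rho\leq\rho_1\}$
consists of two disjoint normal balls which miss $P$. Fix a smooth positive function $\zeta$ on
$M\setminus\{p_1,p_2\}$, equal to $\sqrt\rho$ where $\rho\leq\rho_1$. We let $B$ be the graph of
$$
u\,:=\,-\tfrac43\sqrt r\,\big(\zeta-\sqrt r\,\big)\qquad\hbox{over }\{\rho\geq r\}\,.
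$$
Note that $u=O(\sqrt r)$ uniformly, and that $\Gamma=\{t=0,\ \rho=r\}$.

\smallskip
\emph{Condition} (B1). For $r\leq\rho\leq\rho_1$ put $m=\frac23\sqrt{r/\rho}\leq\frac23$. Then
$$
\partial_\rho u=-m\,,\qquad \partial_\rho^2u=\frac m{2\rho}\,,\qquad |u|\leq2m\rho\,,\qquad
|D^2u|\leq\frac{Cm}\rho\,.
$$
In particular $B$ is spacelike for small $r$, and replacing $g_t,K_t$ by $g,-g$ in \eqref{graph}
produces an error $O(m)$. Since $\Delta_g\rho=(n-1)/\rho+O(\rho)$, we obtain
$$
\omega^{-1}H\,\leq\,-n+Cm+\frac m\rho\Big(\frac1{2(1-m^2)}-(n-1)\Big)
\,\leq\,-n+m\Big(C-\frac2\rho\Big)\,,
$$
with $C$ independent of $r$. This is negative for $\rho\leq\rho_2:=\min\{\rho_1,2/C\}$. On
$\{\rho\geq\rho_2\}$ we have $u\to0$ in $C^2$ as $r\to0$, so $H\to-n$ there.

\smallskip
\emph{Condition} (B2). Along $\Gamma$ we have $N=(3\partial_t-2\partial_\rho)/\sqrt5$ and
$\nu=(2\partial_t-3\partial_\rho)/\sqrt5$. Therefore
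$$
v_{b,c}\,=\,r\big(a\,\partial_t-\tfrac13\,\partial_\rho\big)\,,\qquad
a=\frac{3+2c}{6+9c}\in\big[\tfrac13,\tfrac12\big]\,.
$$
Let $x$ be normal coordinates at $p_i$. In the coordinates $(t/r,x/r)$, the metrics $r^{-2}\gamma$
converge smoothly on compact sets to the Minkowski metric, and the component of $\Gamma$ around
$p_i$ is the unit sphere of $\{t=0\}$. In the limit $J(sv_{b,c})=(1-s/3)^{n-1}$. Its logarithmic
derivative at $s=1$ is $-(n-1)/2<-1$. The parameters $(b,c,s)$ range over a compact set, so (B2)
holds for small $r$.

\smallskip
\emph{Condition} (B3). For $y\in Y$, the vertical segment from $(u(y),y)$ to $(0,y)$ has length
comparable to $\sqrt r$, hence greater than $r$ for small $r$.

\smallskip
It remains to locate these objects. We have $|u|\leq\rho/3$ for small $r$, because
$\frac43(\sqrt{r\rho}-r)\leq\rho/3$. In the Minkowski limit, the segments in (B2) satisfy
$|t|\leq\frac34\rho$ and $\rho\geq\frac23r$. So for small $r$ all the objects lie in
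$$
\mathcal C\,:=\,\big\{\,|t|\leq\tfrac45\rho\,,\ \ \rho\geq r/2\,,\ \ |t|\leq C\sqrt r\,\big\}\,.
$$
The level sets of $t$ are slices, so a causal curve cannot leave the slab $|t|\leq C\sqrt r$ and
come back. In this slab $g_t\geq(9/10)^2g$ for small $r$, so causal curves through $p_i$ satisfy
$|t|\geq\frac9{10}\rho$. They do not meet $\mathcal C$.
\end{proof}

\subsection{Stability argument}

We use Cauchy stability in its local form \cite[Section 7.6]{HE}. Suppose that a sequence of vacuum
data converges in $C^\infty$ on an open set $Q^\circ$, and let $\mathcal O$ be a relatively compact
open subset of the domain of dependence of $Q^\circ$ for the limit data. Then $\mathcal O$
eventually embeds in the developments, by maps which are the identity on the initial hypersurface,
so that the pulled back metrics converge in $C^\infty$.

\begin{proof}[Proof of Theorem \ref{T1}]
Take $g$ from Proposition \ref{data}, and fix $r$, $B$, $\mathcal C$ as in Proposition \ref{exbar}.
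The set $M\cap(J^+(\mathcal C)\cup J^-(\mathcal C))$ is compact and contains neither $p_1$ nor $p_2$.
By Proposition \ref{data}, we can choose balls $V_i\ni p_i$ without nontrivial KIDs, whose closures
are disjoint from this set and from each other. This gives (1). Put $Q=M\setminus(V_1\cup V_2)$. Then
$\mathcal C$ has a neighborhood $\mathcal O$ which is relatively compact in the domain of dependence
of the interior of $Q$.

Let $(M',g',K')$ be a vacuum initial data set containing $Q$, with $(g',K')$ close to $(g,-g)$ in
$C^\infty(Q)$, and let $(Z',\gamma')$ be its development. By Cauchy stability we may regard
$\mathcal O$ as a subset of $Z'$, with $\gamma'$ as close to $\gamma$ on $\mathcal O$ as we wish.
Conditions (B1)--(B3) are strict inequalities over compact families contained in $\mathcal O$. So $B$
is still an $r$-barrier for $Y$ in $Z'$.

The mean curvature of $P$ in $Z'$ may not be constant, and we first correct this. For the metric
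$\gamma$, the linearized mean curvature operator of $P$ is $\Delta_g-n$, which is invertible under
Dirichlet conditions. By the implicit function theorem and elliptic regularity, there is a smooth
$C^2$-small function on $P$, vanishing on $Y$, whose graph $P'\subset\mathcal O$ has $\gamma'$-mean
curvature $-n$. Extend it to a smooth $C^1$-small function supported near $P$. Its graph is a
compactly supported spacelike deformation of $M'$, hence a slice $S$ of $Z'$. This slice contains
$P'$, we have $\partial P'=Y$, and \eqref{untr} holds in $S$ by continuity.

Suppose that $Z'$ has a slice $\Sigma$ with $H_\Sigma\geq0$. Lemma \ref{bar} gives
$Y\subset I^+(\Sigma)$. By Proposition \ref{dir}, the manifold $P'\cong X$ has a metric with $R\geq0$
and positive boundary mean curvature. This contradicts Proposition \ref{knot} and proves (2).
\end{proof}

\section{Localized obstruction}

We deduce Theorem \ref{T2} from the following gluing theorem of Chru\'sciel, Isenberg and Pollack
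\cite[Theorem 1.1]{CIP}, which holds in every dimension $n\geq3$. Consider two smooth vacuum initial
data sets and, in each of them, a relatively compact open set $\Omega_a$, $a=1,2$, with smooth boundary
and without nontrivial KIDs. Then the connected sum at any two points $q_a\in\Omega_a$ carries smooth
vacuum data which coincide with the given ones outside $\Omega_1\cup\Omega_2$.

\begin{proof}[Proof of Theorem \ref{T2}]
Apply Theorem \ref{T1} to $S^n$. Call the resulting metric $g_0$, and set
$Q=S^n\setminus(V_1\cup V_2)$ and $S_\pm=(S^n,g_0,\pm g_0)$. First glue $S_-$ to $S_+$, using the two
copies of $V_2$. The data on $V_1\subset S_-$ are unchanged, so we can glue the result to $(M,g,K)$,
using $V_1$ and $\Omega$. The manifold $M\#S^n\#S^n$ is diffeomorphic to $M$, by a map which is the
identity outside $\Omega$. We obtain vacuum data $(\hat g,\hat K)$ on $M$ which satisfy (1), and
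$\Omega$ now contains copies of both $(Q,g_0,-g_0)$ and $(Q,g_0,g_0)$.

Consider vacuum data close to $(\hat g,\hat K)$ in $C^\infty(\overline\Omega)$. The first copy is a
contracting core, so every slice of the development has a point where $H<0$. Reversing the time
orientation changes the signs of $K$ and $H$, and turns the second copy into a contracting core. So
every slice also has a point where $H>0$.
\end{proof}

\section{Compact and asymptotically Euclidean initial data}\label{appl}

To prove Corollary \ref{C}, it remains to find starting data with a region free of KIDs. On a closed
manifold these are provided by Theorem \ref{T1}. Theorem \ref{T2} with $\Omega=V_1$ then gives the
first part.

On $\R^n$ we start from the metric $g_*$ of Section \ref{geom}, with $\eta$ small in $C^2$. Its scalar
curvature is small and supported in the unit ball. Hence there is a positive solution of
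$-c_n\Delta_{g_*}\varphi+R_{g_*}\varphi=0$ with $\varphi=1+O(|x|^{2-n})$. The metric
$g=\varphi^{4/(n-2)}g_*$ is complete, asymptotically Euclidean and scalar flat, so $(\R^n,g,0)$ is a
vacuum initial data set. We claim that it has no nontrivial KIDs on $\mathbb B_0$.

For $K=0$ and $R_g=0$, a KID $(\psi,\xi)$ consists of a Killing field $\xi$ and a solution of
$$
D^2\psi=\psi\,\Ric_g\,,\qquad \Delta_g\psi=0\,.
$$
Lemma \ref{ckv} gives $\xi=0$. Near a point where $\psi\neq0$, the metric $g$ is static, hence analytic
in harmonic coordinates \cite{Co}. This cannot happen on a boundary sphere of $\mathcal D$, where the
Weyl tensor vanishes identically on one side only. So $\psi$ vanishes on all these spheres. Thus
$\psi(2^{-j}x)=0$ for all $j\geq0$ and all $x$ in a fixed sphere, which gives $\psi(0)=0$ and
$d\psi(0)=0$. Along geodesics, the equation for $\psi$ is a linear second order ODE. It follows that
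$\psi=0$ on $\mathbb B_0$, and the claim is proved.

Theorem \ref{T2} with $\Omega=\mathbb B_0$ now gives the second part of Corollary \ref{C}. \qed

\section{Concluding remarks}

In space dimension at least four, no assumption on the topology guarantees that a vacuum spacetime with
compact slices has a CMC slice, even for generic data. The obstruction can be confined to a ball of the
initial manifold. Since the developments in Corollary \ref{C}(1) have no slice on which $H$ has a sign,
they also have no crushing singularity, in the future or in the past.

The following questions are not settled here.

1) For $n=3$ the submanifold $L$ is a point, and a domain of $\R^3$ bounded by a $2$-sphere is a ball.
So Proposition \ref{knot} has no analogue, and we obtain nothing about vacuum data on $S^3$ or $\R^3$.

2) The expanding data near $(S^n,g_0,g_0)$ never reach a maximal slice. Our argument does not tell
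whether their developments have infinite lifetime, or end in a singularity which is not crushing.

3) Our open sets are open in a $C^k$ topology, with $k$ dictated by Cauchy stability. The conjecture in
\cite{DH} is phrased in the $C^{2,\alpha}$ topology, which would require a different argument.

\end{document}
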